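\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\thick}{\mathsf{thick}}
\DeclareMathOperator{\add}{\mathsf{add}}
\DeclareMathOperator{\per}{\mathsf{per}}
\DeclareMathOperator{\fmod}{\mathsf{mod}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Db}{\mathsf{D^b}}
\newcommand{\Lt}{\otimes^{\mathsf L}}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\ZZ}{\mathcal Z}
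\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Sym}{\mathfrak S}

\begin{document}
\title{Are blocks of finite groups tilting-connected?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that they need not be: there are blocks whose tilting complexes are not all linked by mutations, nor by perverse equivalences. We also answer Rickard's question on the generating condition negatively for blocks. The examples have elementary abelian defect groups and include blocks of symmetric groups. Both results come from a theorem which carries presilting complexes over a finite poset to pretilting complexes over a group algebra. An appendix realizes every directed $\Q$-algebra inside the derived category of a poset.
\end{abstract}
\maketitle

\section{Introduction}

Tilting mutation produces new derived equivalences from old ones, and a symmetric algebra is called \emph{tilting-connected} if all its basic tilting complexes arise from one another in this way \cite{AI,Ai}. The notion has its roots in modular representation theory, where Okuyama's method \cite{Ok} and the perverse equivalences of Chuang and Rouquier \cite{CR2} are main tools for verifying Brou\'e's abelian defect group conjecture. If blocks were tilting-connected, these tools could in principle find every derived equivalence of a block. This is the case for blocks with cyclic defect groups \cite{Ai} and for tame blocks \cite{EJR}.

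A second question goes back to Rickard \cite{R}. Suppose that a perfect complex has no self-extensions in nonzero degrees and has as many nonisomorphic indecomposable summands as the algebra has simple modules. Does it generate the perfect derived category?

For general algebras both questions have negative answers. Disconnected examples, some of them symmetric, are known \cite{AI,Du}. Krah's phantom gives a nongenerating presilting complex of full rank \cite{Kr,Ka}, and Chang and Tang recently obtained such a pretilting module \cite{CT}. To our knowledge, both questions have remained open for blocks. One obstacle is that the Cartan matrix of a block is positive definite, which strongly restricts its idempotent truncations.

This paper answers both questions for blocks. Let $k$ be an algebraically closed field of characteristic $p$, and let $\AGL_1(p)=C_p\rtimes C_{p-1}$. For $d<p$, we say that a block over $k$ is \emph{of type $(p,d)$} if it is $k[\AGL_1(p)^d]$, or $k[\AGL_1(p)\wr\Sym_d]$, or a block of weight $d$ of a symmetric group. Its defect group is then $C_p^d$.

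\begin{theorem*}[Theorem \ref{disconnected}]\label{main1}
For every $m\geq3$ there is an integer $d_0(m)$ with the following property. Let $d\geq d_0(m)$, and let $p\geq(d+1)^3$ be a prime with $p\not\equiv1\pmod m$. Then for every block $b$ of type $(p,d)$:
\begin{enumerate}
\item $b$ is not tilting-connected;
\item some derived equivalence from $b$ to another algebra is not a composition of perverse equivalences;
\item the space of stability conditions on $\Db(\fmod b)$ is disconnected.
\end{enumerate}
\end{theorem*}

Every sufficiently large prime occurs here for a suitable $d$; see Subsection \ref{range}.

\begin{theorem*}[Theorem \ref{rank}]\label{main2}
There is an integer $d_1$ such that, for $d\geq d_1$ and $p\geq(d+1)^3$, every block of type $(p,d)$ has a basic pretilting complex which is not tilting and has as many indecomposable summands as the block has simple modules. This complex has no complement.
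\end{theorem*}

Both are consequences of a transfer theorem (Theorem \ref{transfer}), whose method comes from Aihara and Honma \cite{AH}. They pass between an algebra $\Lambda$, its truncation $e\Lambda e$ and its dg quotient by an idempotent. They compute the cohomology of the dg quotient by Tor groups, and they complete presilting objects generating $\thick(e\Lambda)$ to silting objects. In particular, they find directed algebras as truncations of selfinjective Nakayama algebras. A truncation of a symmetric algebra is symmetric, so that last step is unavailable for blocks. We therefore take a dg quotient first and a truncation afterwards. The outcome is a prescribed incidence algebra, together with some unavoidable cohomology in negative degrees. An unfolding of complexes makes this extra cohomology harmless.

To detect disconnectedness we follow Dugas \cite{Du}, who used a spherical object that is not invariant under an automorphism. Our automorphism is the Frobenius map of $k$. The corresponding argument for stability conditions is used by Nordskova \cite{No}; see also \cite{OY}.

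\section{Main results}

Algebras are finite dimensional and modules are right modules. We write $\per\Lambda$ for the homotopy category of bounded complexes of finitely generated projective $\Lambda$-modules. Let $\T$ be a Hom-finite Krull--Schmidt triangulated category.

\begin{definition}
Let $T$ be an object of $\T$.
\begin{enumerate}
\item It is \emph{presilting} if $\Hom(T,T[j])=0$ for $j>0$, and \emph{pretilting} if this holds for $j\neq0$.
\item A presilting (pretilting) object is \emph{silting} (\emph{tilting}) if $\thick T=\T$.
\item It is \emph{numerically generating} if $K_0(\T/\thick T)=0$.
\end{enumerate}
\end{definition}

Over a symmetric algebra, Serre duality shows that presilting complexes are pretilting.

\begin{notation}
\begin{itemize}
\item For a finite poset $\Omega$, the incidence algebra $k\Omega$ has indecomposable projectives $P_v$ $(v\in\Omega)$, where $\Hom(P_v,P_w)$ is $k$ if $v\leq w$ and $0$ otherwise.
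\item Group algebras and incidence algebras are defined over $\F_p$. Raising coefficients to the $p$-th power induces a triangle autoequivalence $\varphi$ of their derived categories, the \emph{Frobenius twist}. It is not $k$-linear.
\end{itemize}
\end{notation}

We shall use the following known facts.

\begin{proposition}\label{known}
Let $M$ be a silting object and $S$ a presilting object of $\T$.
\begin{enumerate}
\item \cite[Theorem 2.27]{AI} The nonisomorphic indecomposable summands of $M$ form a basis of $K_0(\T)$. Applying this to $\thick S$, we see that $S$ is numerically generating if and only if its summands generate $K_0(\T)$.
\item \cite[Proposition 2.23]{AI} If $\Hom(M,Z[j])=0$ for $j>0$, then $Z\in\add M*\cdots*\add M[l]$ for some $l\geq0$.
\item \cite[Theorems 3.6 and 3.7]{IY} Let $\ZZ$ consist of the objects $X$ with $\Hom(X,S[j])=0=\Hom(S,X[j])$ for $j>0$. The quotient functor induces an equivalence $\ZZ/[S]\simeq\T/\thick S$. An object $X\in\ZZ$ is presilting in $\T/\thick S$ if and only if $S\oplus X$ is presilting in $\T$.
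\item \cite[Theorem 6.5]{DIJ} A two-term presilting complex over an algebra is determined by its class in $K_0$.
\end{enumerate}
\end{proposition}

The transfer theorem needs three preparations:
\begin{itemize}
\item unfolding a complex over a poset (\ref{sub:unfold});
\item computing a dg quotient of $k[\AGL_1(p)]$ (\ref{sub:quotient});
\item completing presilting objects (\ref{sub:bongartz}).
\end{itemize}

\subsection{Unfolding}\label{sub:unfold}

Let $T\in\per k\Omega$ be a presilting complex with terms in degrees $-N,\dots,0$. Put
\[
\Omega'=\Omega\times\{-N,\dots,0\},\qquad A=k\Omega',\qquad J=\rad A,
\]
where $\Omega'$ has the product order. The projection $\Omega'\to\Omega$ induces a functor $\pi:\per A\to\per k\Omega$.

For a complex $U$ over $k\Omega$ with terms in these degrees, let $U^\sharp\in\per A$ be obtained by replacing each summand $P_v$ in degree $i$ with $P_{(v,i)}$, keeping the matrices of the differential. Let $E$ be the direct sum of the contractible complexes $P_v\xrightarrow{1}P_v$ in degrees $i,i+1$, for $v\in\Omega$ and $-N\leq i<0$. Put $T'=(T\oplus E)^\sharp$.

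\begin{lemma}\label{unfold}
\begin{enumerate}
\item $T'$ is presilting and $\pi T'\simeq T$.
\item $\Hom_{\D(A)}(T',T'\Lt_AJ[j])=0$ for $j\geq2$.
\item $T'$ is silting if and only if $T$ is. If $T$ is numerically generating, then so is $T'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The complexes $\Hom^\bullet(T',T')$ and $\Hom^\bullet(T\oplus E,T\oplus E)$ agree in degrees $\geq0$. Hence their cohomologies agree in degrees $\geq1$. Moreover $\pi T'=T\oplus E$.

(2) Each indecomposable projective occurs in at most one degree of $T'$. So the complex $\Hom^\bullet(T',T'\otimes_AA/J)$ is concentrated in degree $0$. Now use (1) and the sequence $0\to J\to A\to A/J\to0$.

(3) Let $\lambda:\per k\Omega\to\per A$ be induced by $v\mapsto(v,0)$. The cones of the maps $P_{(v,i)}\to P_{(v,0)}$ lie in $\thick E^\sharp$, and hence so does the cone of the natural map $T^\sharp\to\lambda T$. Thus $\thick T'=\thick(\lambda T\oplus E^\sharp)$, and every $P_{(v,i)}$ is isomorphic to $\lambda P_v$ modulo $\thick T'$. This shows that both properties pass from $T$ to $T'$. If $T'$ generates, then so does $\pi T'\simeq T$.
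\end{proof}

\subsection{A dg quotient of a Brauer star}\label{sub:quotient}

The algebra $B=k[\AGL_1(p)]$ is the Nakayama algebra with $p-1$ simple modules whose projectives have length $p$. Its indecomposable projectives $Q_a$ $(a\in\Z/(p-1))$ come with maps $x:Q_a\to Q_{a+1}$ satisfying $x^p=0$. The space $\Hom(Q_a,Q_b)$ has basis
\[
\{x^l\mid 0\leq l\leq p-1,\ l\equiv b-a \!\!\pmod{p-1}\}.
\]
This presentation is defined over $\F_p$.

Fix $s\geq1$ and $t\geq2$. Let $W\subset\Z/(p-1)$ be a disjoint union of intervals $W_1,\dots,W_d$ with $s$ elements each, such that each interval is immediately preceded by $t$ elements outside $W$. Let $g$ be the idempotent of the vertices outside $W$. Then $\overline B=B/BgB$ is the incidence algebra of the disjoint union of the chains $W_i$. As in \cite[Section 2.2]{AH}, define a complex of bimodules $\Gamma_B$ by the triangle
\[
Bg\Lt_{gBg}gB\longrightarrow B\longrightarrow\Gamma_B\longrightarrow(Bg\Lt_{gBg}gB)[1].
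\]

\begin{lemma}\label{star}
As bimodules, $H^0(\Gamma_B)=\overline B$ and $H^{-1}(\Gamma_B)\simeq\rad\overline B$. Moreover $H^j(\Gamma_B)=0$ for $j>0$ and for $1-2t\leq j\leq-2$.
\end{lemma}

\begin{proof}
The statements for $j\geq0$ are clear. The cohomology is killed by $g$ on both sides, so it suffices to compute $\Hom(Q_a,Q_b\Lt_B\Gamma_B[j])$ for $a,b\in W$. After a rotation and renumbering, we may assume that $b\in W_1=\{1,\dots,s\}$ and $1\leq a\leq p-1-t$. Consider the complex
\[
Q_{1-t}\xrightarrow{x^{p-1}}Q_{1-t}\xrightarrow{x}\cdots\xrightarrow{x}Q_{-1}\xrightarrow{x^{p-1}}Q_{-1}\xrightarrow{x}Q_0\xrightarrow{x^{p-1}}Q_0\xrightarrow{x^b}Q_b\to0 .
\]

For $c\notin W$, it becomes exact under $\Hom(Q_c,-)$, except possibly at the leftmost term. Indeed, every path from $c$ to $b$ passes through $0$. A nonzero path into $0$ which is killed by $x^b$ starts at one of $0,\dots,b-1$, so if it starts outside $W$ it equals $x^{p-1}$. Exactness at the other terms is immediate. Hence the terms to the left of $Q_b$, placed in degrees $1-2t,\dots,0$, extend to a complex $K$ over $\add gB$ with $K\simeq Q_bg\Lt_{gBg}gB$. The cone of $K\to Q_b$ is $Q_b\Lt_B\Gamma_B$.

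For $0\leq i<t$, the space $\Hom(Q_a,Q_{-i})$ is spanned by $x^{p-1-i-a}$. On these spaces the differentials $x$ are bijective and the differentials $x^{p-1}$ vanish. Therefore $H^j\Hom(Q_a,K)=0$ for $2-2t\leq j\leq-1$, which gives the asserted vanishing.

Furthermore, $H^0\Hom(Q_a,K)$ is one-dimensional, spanned by $z_{a,b}=x^b\otimes x^{p-1-a}$. Its image $x^{p-1-a+b}$ in $\Hom(Q_a,Q_b)$ vanishes exactly when $a<b$, and this forces $a\in W_1$. So $H^{-1}(\Gamma_B)$ has a basis indexed by the pairs $a<b$ in a common interval. The arrows inside the interval send $z_{a,b}$ to $z_{a,b+1}$ and to $z_{a-1,b}$. This is the bimodule $\rad\overline B$.
\end{proof}

\subsection{A Bongartz-type lemma}\label{sub:bongartz}

The completion in \cite[Section 2.2]{AH} applies to presilting objects which generate a given truncation. For Theorem \ref{main2} we also need to treat those which do not. This is possible when the truncation is directed in a long range of degrees.

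\begin{lemma}\label{bongartz}
Let $\U$ be a Hom-finite Krull--Schmidt triangulated category with a silting object $M$. Let $P_1,\dots,P_s\in\add M$ and put $S=\bigoplus_aP_a$. Let $d,N\geq0$ and $n\geq s(d+1)+N$ be integers such that
\begin{enumerate}[{\rm(i)}]
\item $\Hom(M,M[j])=0$ for $-n\leq j<-d$;
\item $\Hom(P_a,P_b[j])=0$ for $a\leq b$ and $j\geq-n$, except that $\End(P_a)=k$.
\end{enumerate}
Then there is an object $C$ such that the following hold for every presilting object $T\in\add S*\cdots*\add S[N]$.
\begin{enumerate}
\item $T\oplus C$ is presilting.
\item $T\oplus C$ is silting if and only if $\thick T=\thick S$.
\item $K_0(\U/\thick(T\oplus C))$ is generated by the classes of the $P_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $r=s(d+1)$, and let $C_0$ be an indecomposable summand of $M$. For $a=1,\dots,s$, let $C_a$ be the cone of the evaluation map
\[
V_a=\bigoplus_{j=-n}^0\Hom(P_a,C_{a-1}[j])\otimes_kP_a[-j]\longrightarrow C_{a-1}.
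\]
We claim that $C_a$ is an iterated extension of $C_0$ and objects $P_b[i]$ with $1\leq i\leq a(d+1)$, and that $\Hom(P_b,C_a[j])=0$ for $b\leq a$ and $j\geq-n$.

Assume the claim for $a-1$. By (i), only indices $j\geq-d-(a-1)(d+1)$ contribute to $V_a$, which gives the first assertion. By (ii), the map $\Hom(P_a,V_a[j])\to\Hom(P_a,C_{a-1}[j])$ is bijective for $j\geq-n$, and $\Hom(P_b,V_a[j])=0$ for $b<a$ and $j\geq-n$. This gives the second.

Let $C$ be the direct sum of the objects $C_s[-r]$, over all indecomposable summands $C_0$ of $M$.

(1) The object $C$ is built from $\add M[i]$ with $i\leq0$, so $\Hom(C,T[j])=0$ for $j>0$. As $n\geq r+N$, the claim gives
\begin{equation}\label{TC}
\Hom(T,C[j])=0\qquad(j\geq0).
\end{equation}
For $j>0$ we have $\Hom(M,C[r+j])=0$, and $\Hom(P_b[i],C[r+j])=0$ for $1\leq i\leq r$ by the claim. Hence $\Hom(C,C[j])=0$.

(3) Each $C_0$ differs from $C_s$ by an iterated extension of shifts of the $P_a$, and the objects $C_0$ generate $K_0(\U)$.

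(2) For the same reason $\thick(S\oplus C)=\U$, which proves the `if' part. Conversely, let $T\oplus C$ be silting, and consider the quotient functor
\[
\rho:\U/\thick T\longrightarrow\U/\thick S .
\]
Statement (1) and \eqref{TC} apply to $S$ as well as to $T$. By Proposition \ref{known}(3), $C$ is silting in both quotients, and its endomorphism ring in both is $\End_\U(C)$.

Let $Z$ be a nonzero object of $\U/\thick T$. After a shift, we have $\Hom(C,Z)\neq0$ and $\Hom(C,Z[j])=0$ for $j>0$. By Proposition \ref{known}(2), $Z\in\add C*\cdots*\add C[l]$ for some $l$. The first two layers give a map $C'\to C''$ in $\add C$ such that $\Hom(C,Z)$ is the cokernel of $\Hom(C,C')\to\Hom(C,C'')$. Since $\rho C$ is presilting with the same endomorphism ring, $\Hom(\rho C,\rho Z)$ is the same cokernel. Thus $\rho Z\neq0$. So $\rho$ has zero kernel, which means that $\thick S=\thick T$.
\end{proof}

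\subsection{From posets to group algebras}

We can now prove the transfer theorem.

\begin{theorem}\label{transfer}
Let $\Omega$ be a nonempty finite poset, and let $T\in\per k\Omega$ be a presilting complex with terms in degrees $-N,\dots,0$. Assume that
\[
d\geq(N+1)|\Omega|\qquad\text{and}\qquad p\geq(d+1)^3 .
\]
Let $G$ be $\AGL_1(p)^d$ or $\AGL_1(p)\wr\Sym_d$. Then there are a pretilting complex $X\in\per kG$, a direct summand $X_1$ of $X$, and a triangle functor $F:\per kG\to\per k\Omega$ commuting with $\varphi$, such that
\begin{enumerate}
\item $F(X_1)\simeq T$;
\item $X$ is tilting if and only if $T$ is silting;
\item if $T$ is numerically generating, then so is $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\Omega'$, $A$, $J$ and $T'$ from Subsection \ref{sub:unfold}. Put
\[
s=|\Omega'|\leq d,\qquad t=s(d+1),\qquad n=2t-1 .
\]
Then $n\geq s(d+1)+N$, and $d(s+t)\leq d^2(d+2)\leq p-1$. So we may choose $W_1,\dots,W_d$ as in Subsection \ref{sub:quotient}. Write $\Lambda=kG=R\rtimes H$, where $R=B^{\otimes d}$ and $H$ is trivial or $\Sym_d$.

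\smallskip
\emph{Step 1: the dg quotient.}
The idempotent $f=1-(1-g)^{\otimes d}$ is $H$-invariant. Put
\[
\U=\per\Lambda/\thick(f\Lambda),\qquad\Gamma=\Gamma_B^{\otimes d}\otimes_R\Lambda .
\]
As a complex of right $\Lambda$-modules, the cocone of $\Lambda\to\Gamma$ lies in the localizing subcategory generated by $f\Lambda$, and $\Gamma f$ is acyclic. By the localization theorem \cite[Theorem 2.1]{N}, for $Y,Y'\in\per R$ we obtain
\begin{equation}\label{hom}
\Hom_\U(Y\otimes_R\Lambda,\,Y'\otimes_R\Lambda[j])\simeq\Hom_{\D(R)}(Y,\,Y'\Lt_R\Gamma[j]).
\end{equation}
For $I\subseteq\{1,\dots,d\}$, let $J_I$ be the ideal of $\overline B^{\otimes d}$ which has the factor $\rad\overline B$ in the positions $I$ and $\overline B$ elsewhere. Lemma \ref{star} and the K\"unneth formula show that $H^j(\Gamma)=0$ for $j>0$, and that
\begin{equation}\label{kunneth}
H^{-j}(\Gamma)\simeq\bigoplus_{h\in H}\ \bigoplus_{|I|=j}J_I\,h\qquad(0\leq j\leq n)
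\end{equation}
as $R$-bimodules. In particular, the image $M$ of $\Lambda$ in $\U$ is a silting object satisfying condition (i) of Lemma \ref{bongartz}.

\smallskip
\emph{Step 2: the truncation.}
For each $u\in\Omega'$, choose a linear extension of $\Omega'$ in which the elements $\geq u$ come last. The order of $\Omega'$ is the intersection of these $s$ linear orders. Repeating some of them, we get order-preserving bijections $\iota_i:\Omega'\to W_i$ $(1\leq i\leq d)$ such that $v\leq w$ if and only if $\iota_i(v)\leq\iota_i(w)$ for all $i$.

Let $e_v\in R$ be the idempotent of the vertex $(\iota_1(v),\dots,\iota_d(v))$, and put $e=\sum_ve_v$. The paths which stay inside the intervals define an algebra homomorphism $A\to eRe$. We claim that, as $A$-bimodules,
\begin{equation}\label{layers}
H^0(e\Gamma e)=A,\qquad H^{-j}(e\Gamma e)\simeq J^{\oplus\binom dj}\quad(1\leq j\leq n).
\end{equation}
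Indeed, $eJ_Ihe=0$ for $h\neq1$, because $\overline B$ has no paths between different intervals. Also $eJ_Ie$ is the ideal of $A$ spanned by the pairs $v\leq w$ with $\iota_i(v)\neq\iota_i(w)$ for all $i\in I$. Each $\iota_i$ is injective, so this ideal is $J$ whenever $I\neq\emptyset$. Thus \eqref{layers} follows from \eqref{kunneth}.

List the objects $e_v\Lambda$ of $\U$ as $P_1,\dots,P_s$, in the decreasing order of a linear extension. By \eqref{hom} and \eqref{layers}, they satisfy condition (ii) of Lemma \ref{bongartz}.

\smallskip
\emph{Step 3: the induced complex.}
Let $T_1$ be the image of $T'\otimes_Ae\Lambda$ in $\U$. By \eqref{hom},
\[
\Hom_\U(T_1,T_1[i])\simeq\Hom_{\D(A)}(T',\,T'\Lt_Ae\Gamma e[i]).
\]
Let $i>0$, and filter $e\Gamma e$ by its standard truncations. The part in degrees $<-n$ contributes nothing, as $T'$ lies in degrees $-N,\dots,0$ and $n\geq N$. The layer $H^0=A$ contributes nothing by Lemma \ref{unfold}(1). For $1\leq j\leq n$, the layer in degree $-j$ contributes copies of $\Hom(T',T'\Lt_AJ[i+j])$, which vanishes by Lemma \ref{unfold}(2). Hence $T_1$ is presilting.

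\smallskip
\emph{Step 4: completing and lifting.}
Take $C$ from Lemma \ref{bongartz}. By Proposition \ref{known}(3), there is a presilting complex $X=f\Lambda\oplus X_1\oplus X_2$ such that $X_1$ and $X_2$ have images $T_1$ and $C$ in $\U$. It is pretilting because $\Lambda$ is symmetric, and
\[
\per\Lambda/\thick X\simeq\U/\thick(T_1\oplus C).
\]
We have $e(\Lambda/\Lambda f\Lambda)e=A$, and $A$ has finite global dimension. So we may define
\[
F_0:\per\Lambda\to\per A,\qquad F_0(Y)=(Y\Lt_\Lambda\Lambda/\Lambda f\Lambda)e .
\]
This functor kills $f\Lambda$, so it factors through $\U$. It sends $T_1$ to $T'$ and $e\Lambda$ to $A$. The functor $F=\pi F_0$ is defined over $\F_p$, hence commutes with $\varphi$, and it satisfies (1).

By Lemma \ref{bongartz}(2), $X$ is tilting if and only if $\thick T_1=\thick(e\Lambda)$ in $\U$. The functors $F_0$ and $-\otimes_Ae\Lambda$ show that this is equivalent to $\thick T'=\per A$. So (2) follows from Lemma \ref{unfold}(3).

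Finally, if $T$ is numerically generating, then so is $T'$. Hence the classes of the $e_v\Lambda$ vanish in $K_0(\U/\thick T_1)$, and Lemma \ref{bongartz}(3) gives (3).
\end{proof}

\section{Applications}

We apply Theorem \ref{transfer} to two kinds of complexes over posets:
\begin{itemize}
\item tilting complexes which are not defined over $\F_p$ (\ref{sub:lens});
\item presilting complexes of full rank which do not generate (\ref{sub:rank}).
\end{itemize}

Let $G$ be as in Theorem \ref{transfer}. It has a self-centralizing normal Sylow subgroup $C_p^d$, so $kG$ is a block. Its simple modules are those of $C_{p-1}^d$ or $C_{p-1}\wr\Sym_d$, and these are defined over $\F_p$. Thus $\varphi$ fixes every simple and every projective $kG$-module, and acts trivially on $K_0(\per kG)$ and $K_0(\fmod kG)$.

For $d<p$, a block of weight $d$ of a symmetric group is derived equivalent to $k[\AGL_1(p)\wr\Sym_d]$. This is Brou\'e's conjecture for symmetric groups, proved in \cite{CK,CR1}. So every block of type $(p,d)$ is derived equivalent to one of our algebras $kG$.

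\subsection{Tilting-disconnected blocks}\label{sub:lens}

Let $m\geq3$ be prime to $p$. Fix a finite triangulation $\Sigma$ of the lens space $S^3/C_m$, and let $\Omega_m$ be the set of its simplices, ordered by reverse inclusion. Local systems on $\Sigma$ are $k\Omega_m$-modules. Let $L$ be the rank one local system whose monodromy is a primitive $m$-th root of unity. Then $\varphi^aL\simeq L$ only if $p^a\equiv1\pmod m$.

\begin{lemma}\label{lens}
There is a tilting complex $T$ over $k\Omega_m$ with terms in degrees $-3,\dots,0$ such that $H^0(T)\simeq L^{\oplus|\Omega_m|}$.
\end{lemma}

\begin{proof}
Consider the simplicial chain complex with $\bigoplus_{\dim c=j}L(c)\otimes P_c$ in degree $-j$. Its value at a simplex $b$ is the chain complex of the closed simplex $b$ with coefficients in $L$. So it is a projective resolution of $L$. It follows that $\bigoplus_j\Hom(L,L[j])\simeq H^*(\Sigma;k)$, which is $k$ in degrees $0$ and $3$ and zero otherwise.

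Apply the Nakayama functor $\nu$ to this resolution. Its value at $b$ becomes the chain complex of $\Sigma$ relative to the complement of the open star of $b$, with coefficients in $L$. Since $\Sigma$ is a closed oriented $3$-manifold, the only homology is in degree $3$. The fundamental class identifies it with $L(b)$, naturally in $b$. Hence $\nu L\simeq L[3]$, and $L$ is $3$-spherical.

The twist along a spherical object is an autoequivalence \cite{ST}, so it sends $k\Omega_m$ to a tilting complex. By Serre duality, $\Hom(L,k\Omega_m[j])$ has dimension $|\Omega_m|$ for $j=3$ and vanishes otherwise. This tilting complex is therefore the cone of a map $L[-3]^{\oplus|\Omega_m|}\to k\Omega_m$. Let $T$ be its shift by $[2]$.
\end{proof}

Put $d_0(m)=\max\{m,4|\Omega_m|\}$.

\begin{proposition}\label{nondescent}
Let $d\geq d_0(m)$ and $p\geq(d+1)^3$. There is a basic tilting complex $X$ over $kG$ such that $\varphi^aX\not\simeq X$ whenever $p^a\not\equiv1\pmod m$. In particular, $X$ is not defined over such a field $\F_{p^a}$, although $\F_p$ is a splitting field for $G$.
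\end{proposition}

\begin{proof}
Apply Theorem \ref{transfer} to the complex $T$ of Lemma \ref{lens}. Let $X$ be the basic form of the resulting tilting complex, so that $X_1\in\add X$. Suppose that $\varphi^aX\simeq X$. The indecomposable summands of $X$ have distinct classes in $K_0$, and $\varphi$ fixes these classes. So $\varphi^a$ fixes each summand, and $\varphi^aX_1\simeq X_1$. Applying $F$ and taking $H^0$, we get $\varphi^aL\simeq L$. Hence $p^a\equiv1\pmod m$.
\end{proof}

We need two properties of perverse equivalences from \cite{CR2}. The inverse of a perverse equivalence is perverse. Also, the $t$-structure pulled back along a perverse equivalence is determined by the original $t$-structure together with the defining data, namely a filtration of the set of simple objects and a perversity function.

\begin{theorem}\label{disconnected}
Let $d\geq d_0(m)$, and let $p\geq(d+1)^3$ satisfy $p\not\equiv1\pmod m$. Let $b$ be a block of type $(p,d)$.
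\begin{enumerate}
\item The basic tilting complexes over $b$ are not all linked by mutations, even if we allow mutations at decomposable summands and shifts.
\item Some derived equivalence out of $b$ is not a composition of perverse equivalences.
\item The space of stability conditions on $\Db(\fmod b)$ is disconnected.
\end{enumerate}
\end{theorem}

\begin{proof}
Identify $\Db(\fmod b)$ with $\Db(\fmod kG)$. Call a basic tilting complex $M$ \emph{fixed} if $\varphi M\simeq M$. Then $kG$ is fixed, and the complex $X$ of Proposition \ref{nondescent} is not.

(1) Let $M$ be fixed, and let $M'\in\add M*\add M[1]$ be basic tilting. Then $M'$ and $\varphi M'$ are two-term tilting complexes over $\End(M)$ with the same class in $K_0$. By Proposition \ref{known}(4), $M'$ is fixed. Shifts of fixed complexes are fixed. Every left or right mutation of $M$ is a shift of such an $M'$, so $X$ cannot be reached from $kG$.

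(2) Let $M$ be fixed. Then $\varphi$ preserves the heart of $M$ and fixes each of its simple objects, because their classes in $K_0$ are distinct. Suppose that the heart of $M'$ is obtained from it by a perverse equivalence. Then the heart of $\varphi M'$ is obtained by a perverse equivalence with the same data, so $M'$ is fixed. Thus $kG$ and $X$ are not linked by perverse equivalences. As being linked is an equivalence relation, at least one of them is not linked to the tilting complex $b$.

(3) The central charge is a local homeomorphism from the space of stability conditions to $\Hom(K_0(\fmod kG),\mathbb C)$ \cite{Br}. The twist $\varphi$ acts continuously and preserves central charges, so its fixed locus is open and closed. This locus contains the stability conditions with heart $\fmod kG$. It contains none of those whose heart is the length category $\fmod\End(X)$.
\end{proof}

\subsection{Pretilting complexes without complement}\label{sub:rank}

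\begin{lemma}\label{phantom}
There are a finite poset $\Omega$ and an integer $N$ such that, for all sufficiently large $p$, the algebra $k\Omega$ has a presilting complex with terms in degrees $-N,\dots,0$ which is numerically generating and not silting.
\end{lemma}

\begin{proof}
Let $Y$ be the blow-up of $\mathbb P^2_{\mathbb C}$ in ten general points. It has a full strong exceptional sequence of $13$ line bundles. By Krah's theorem \cite[Theorem 1.1]{Kr}, it also has an exceptional sequence of $13$ line bundles which is not full. The generality needed there is the vanishing of sections of finitely many line bundles, a nonempty Zariski open condition. So we may choose the ten points over $\Q$. Both sequences are then defined over $\Q$. We obtain a directed $\Q$-algebra $A$ with $13$ simple modules such that $\per A$ has a non-full exceptional sequence of length $13$.

By Proposition \ref{universal}, there are a poset $\Omega$ and a full exceptional sequence in $\per\Q\Omega$ whose first $13$ terms generate a category equivalent to $\per A$. Replace these terms by Krah's sequence. This gives an exceptional sequence $(E_a)$ of length $|\Omega|$. Its Gram matrix for the Euler form is unitriangular, so its classes form a basis of $K_0$. Since Krah's sequence generates a proper admissible subcategory of $\per A$, there is an object $Z\neq0$ with $\Hom(E_a,Z[j])=0$ for all $a$ and $j$. After suitable shifts of the $E_a$, the sum $T=\bigoplus_aE_a$ is presilting and has terms in degrees $-N,\dots,0$ for some $N$.

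The complexes $E_a$ and $Z$ are defined over $\Z[1/l]$ for some $l$. For almost all $p$, reduction modulo $p$ preserves their classes and the dimensions of all Hom spaces between their shifts. For such $p$, the reduction of $T$ is presilting and numerically generating, and it is orthogonal to the nonzero reduction of $Z$.
\end{proof}

\begin{theorem}\label{rank}
There is an integer $d_1$ with the following property. Let $b$ be a block of type $(p,d)$ with $d\geq d_1$ and $p\geq(d+1)^3$, and let $\ell$ be its number of simple modules. Then $b$ has a basic pretilting complex with $\ell$ indecomposable summands, linearly independent in $K_0$, which is not a direct summand of any tilting complex.
\end{theorem}

\begin{proof}
The statement is invariant under derived equivalence, so let $b=kG$. Choose $d_1\geq(N+1)|\Omega|$ so large that Lemma \ref{phantom} applies to all $p\geq(d_1+1)^3$. Theorem \ref{transfer} gives a numerically generating pretilting complex $X$ with $\thick X\neq\per kG$. By Proposition \ref{known}(1), we can choose $\ell$ indecomposable summands of $X$ with linearly independent classes. Their sum $X'$ does not generate. A basic tilting complex has exactly $\ell$ indecomposable summands, so one containing $X'$ would equal $X'$. This is impossible.
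\end{proof}

\subsection{Remark on the range of primes}\label{range}

The group $C_m$ acts freely on the join of two $3m$-gons, and the quotient of the second barycentric subdivision triangulates $S^3/C_m$. So we may arrange that $d_0(m)=O(m^2)$. The least $m\geq3$ not dividing $p-1$ is $O(\log p)$. Consequently, for \emph{every} sufficiently large prime $p$, Theorem \ref{disconnected} provides tilting-disconnected blocks of symmetric groups in characteristic $p$.

The bounds are far from optimal. The method needs long intervals in $\Z/(p-1)$ and says nothing about small primes. We also do not claim that the target of the equivalence in Theorem \ref{disconnected}(2) is again a block.

\appendix
\section{Directed algebras over $\Q$ occur inside posets}

This appendix proves the embedding used in Lemma \ref{phantom}. It is a combinatorial analogue of Orlov's realization of exceptional sequences on projective varieties \cite{Or}. In an exceptional sequence $(E_a)$, we require $\Hom(E_b,E_a[j])=0$ for $a<b$ and all $j$. An algebra is \emph{directed} if its indecomposable projectives form an exceptional sequence in some order.

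\begin{lemma}\label{spaces}
Let $V$ be a bounded complex of covariant functors from a finite poset $\Omega$ to finite dimensional $\Q$-vector spaces. There are a finite simplicial complex $Y$ and subcomplexes $Y_v$, with $Y_v\subseteq Y_w$ for $v\leq w$, such that the reduced chain complex $v\mapsto\widetilde C_*(Y_v;\Q)$ is quasi-isomorphic to a shift of $V$.
\end{lemma}

\begin{proof}
Let $R_u$ be the projective functor with value $\Q$ at the elements $v\geq u$ and $0$ elsewhere. Up to quasi-isomorphism, $V$ is obtained from $0$ by taking finitely many cones of maps out of shifts of the $R_u$. A point realizes $0$.

Suppose that $(Y_v)$ realizes $V'$, and let $\alpha:R_u[i]\to V'$ be a map. It corresponds to a reduced rational homology class of $Y_u$. Suspending $Y$ and all the $Y_v$ only shifts the chain complexes. By Serre's theorem, rational stable homotopy coincides with reduced rational homology \cite{Se}. So after enough suspensions, a nonzero multiple of $\alpha$ is represented by a map from a sphere to $Y_u$. Replacing $\alpha$ by this multiple does not change its cone.

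Choose a simplicial approximation of this map. Attach its simplicial mapping cone \cite[Section 2.C]{Ha} to $Y$ and to those $Y_v$ with $v\geq u$. The new family realizes the cone of $\alpha$.
\end{proof}

\begin{proposition}\label{universal}
Let $A$ be a basic directed $\Q$-algebra with $l$ simple modules. There are a finite poset $\Omega$ and a full exceptional sequence in $\per\Q\Omega$ whose first $l$ terms have as their sum a pretilting complex $U$ with $\End(U)\simeq A$. In particular, $\thick U\simeq\per A$.
\end{proposition}

\begin{proof}
The last assertion follows from the others by \cite{Ke}. We use induction on $l$, the case $l=1$ being trivial. Let $(Q_1,\dots,Q_l)$ be the exceptional sequence of projective $A$-modules. Put $Q'=Q_2\oplus\cdots\oplus Q_l$ and $A_0=\End(Q')$, and let $\Omega_0$ and $U_0$ be given for $A_0$.

As $A_0$ has finite global dimension, there is $Z\in\thick U_0$ such that $\Hom(Z,U_0[j])=0$ for $j\neq0$ and $\Hom(Z,U_0)\simeq\Hom(Q_1,Q')$ as left $A_0$-modules. Apply Lemma \ref{spaces} to $v\mapsto\Hom^\bullet(Z,P_v)$.

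Let $\Omega$ be the disjoint union of $\Omega_0$ and the set of simplices of $Y$, including the empty simplex. Order the simplices by inclusion, keep the order of $\Omega_0$, and declare $c<v$ when $c$ is a simplex of $Y_v$. Let $E$ be the complex with $\bigoplus_{|c|=j}P_c$ in degree $j$ and the simplicial coboundary as differential. For $b\in\Omega$, the complex $\Hom^\bullet(E,P_b)$ is, up to a fixed shift, the augmented chain complex on the simplices $c\leq b$. Therefore:
\begin{itemize}
\item it is acyclic if $b$ is a nonempty simplex;
\item it is $\Q$ if $b$ is the empty simplex;
\item as a functor of $b\in\Omega_0$, it is quasi-isomorphic to a shift of $\Hom^\bullet(Z,P_b)$.
\end{itemize}
The first two statements show that $E$ is exceptional. There are no maps from $P_v$ to $P_c$ for $v\in\Omega_0$ and a simplex $c$. So we obtain a full exceptional sequence in $\per\Q\Omega$ by listing the $P_c$ with $c\neq\emptyset$ by increasing dimension, then $E$, and then the given sequence for $\Omega_0$.

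By the third statement, a suitable shift $U_1$ of $E$ satisfies $\Hom(U_1,U_0[j])\simeq\Hom(Z,U_0[j])$ as left $A_0$-modules for all $j$. Hence $U=U_1\oplus U_0$ is pretilting and $\End(U)\simeq A$. It remains to mutate the objects $P_c$ to the right past the summands of $U$.
\end{proof}

\end{document}
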